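# The asymptotic number of polynomial threshold functions of sublinear degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T(n,d)$ be the number of Boolean functions of $n$ variables that are signs of real polynomials of degree at most $d$. A conjecture stated by Baldi and Vershynin says that $T(n,d)$ is asymptotic to the classical hyperplane-arrangement upper bound. Below degree $n/2$ this was known only for $d=1$. Even for $d=2$, the best bounds differed by a factor $2^{\Theta(n^2)}$. We prove the conjecture for every $d=o(n)$, with relative error $O((d/n)^{1/5})$. The main step restricts the arrangement to random three-dimensional subspaces and applies the Szemerédi–Trotter theorem there.

## 1. Introduction

Write
$$\Omega=\{0,1\}^n,\qquad N=2^n,\qquad M(u,t)=\sum_{s\le t}\binom us,\qquad m=M(n,d).$$
For $x\in\Omega$, let $\phi(x)=(\prod_{i\in S}x_i)_{|S|\le d}\in\mathbb Z^m$. A *polynomial threshold function* of degree at most $d$ is a function $x\mapsto\operatorname{sgn}\langle a,\phi(x)\rangle$, where none of the inner products is zero.

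These functions correspond to the chambers of the arrangement $\mathcal A$ of hyperplanes $H_x=\phi(x)^\perp$ in $\mathbb R^m$. The Schläfli–Cover bound [7] therefore gives
$$T(n,d)\le Q(n,d):=2\sum_{i=0}^{m-1}\binom{N-1}{i}.$$
Saks [14] asked for the asymptotic behaviour of $T(n,d)$. Baldi and Vershynin [6, Conjecture 8.2], following Anthony [2], state the conjecture that $T(n,d)\sim Q(n,d)$ for all degrees.

### Previous results

* For $d=1$, Zuev [19] proved $\log T\sim\log Q$, and Kahn, Komlós and Szemerédi [9] proved $Q/T\le 2^{O(n)}$. Xie [17] recently proved $T/Q=1-O(n^{-99})$. That paper also discusses an earlier claimed proof of $T\sim Q$ by Irmatov.
* For fixed $d$, Baldi and Vershynin [6] proved $\log T\sim\log Q$, using work of Abbe, Shpilka and Wigderson [1].
* Anthony [5] extended the logarithmic equivalence to all degrees. For $2\le d\le10^{-4}n$ he proved
$$\log_2(Q/T)\le(n+1)\log_2(N/m)+O(1).$$
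To our knowledge this bound, of order $n^2$, is the best previous one in that range.
* For $d\ge\lceil n/2\rceil$, Anthony [4] proved $T\sim Q\sim 2^N$.

### New results

Throughout, $C$ denotes an absolute constant, which may change from line to line.

**Theorem 1.** For all $2\le d\le n$,
$$\bigl(1-C(d/n)^{1/5}\bigr)\,Q(n,d)\le T(n,d)\le Q(n,d).$$
In particular, if $2\le d=o(n)$, then
$$T(n,d)\sim Q(n,d)\sim\frac{2^{\,n(m-1)+1}}{(m-1)!}.$$

Thus the conjecture holds for every fixed degree and for all sublinear degrees. For $d\le cn$, with $c>0$ a small absolute constant, the theorem determines $T(n,d)$ within a factor of $2$. We do not prove the conjecture for degrees below $n/2$ that are proportional to $n$.

Theorem 1 rests on a result about random points. For $A\subseteq\Omega$, put
$$\operatorname{cl}(A)=\{y\in\Omega:\phi(y)\in\operatorname{span}_{\mathbb R}\phi(A)\},\qquad \nu(A)=|\operatorname{cl}(A)\setminus A|.$$
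Let $x_1,x_2,\dots$ be independent uniform points of $\Omega$, and let $A_j=\{x_1,\dots,x_j\}$.

**Theorem 2.** Let $2\le d\le n$.

(a) The vectors $\phi(x_1),\dots,\phi(x_m)$ form a basis of $\mathbb R^m$ with probability at least $1-C(d/n)^{2/5}$.

(b) For every $K\ge1$, we have $\Pr(\nu(A_{m-1})\ge K)\le C\bigl(K^{-1/2}+(d/n)^{1/5}\bigr)$.

(c) We have $\Pr(\nu(A_{m-2})=0)\ge1-C(d/n)^{2/15}$.

For fixed $d$, Luh [12] proved that the probability in (a) tends to one. Part (a) gives this for all $d=o(n)$. Part (c) is a higher-degree analogue of Odlyzko's theorem [13] that reaches within two of the dimension. The analogue in [6] allows fewer than $M(n-Cn/\log n,d)$ points, although with a smaller failure probability.

The *specification number* of a function in a class is the least number of labelled points that determine it within the class.

**Theorem 3.** For $2\le d\le n$, the average specification number $\bar\sigma_{n,d}$ of polynomial threshold functions of degree at most $d$ satisfies
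$$\bigl(1-C(d/n)^{1/5}\bigr)(2m-2)\le\bar\sigma_{n,d}\le2m-2.$$

The previous bounds were $m\le\bar\sigma_{n,d}\le2m-2$ [3, Proposition 4.19]. Xie [17] settled the case $d=1$.

### Method

Here, as in Anthony [3], threshold functions are chambers and are studied through restrictions of the arrangement. That paper restricts to a single hyperplane in order to count facets. We restrict to the intersection of $m-3$ random hyperplanes. The restricted arrangement is dual to a weighted set of points in the real projective plane.

We first show that linear relations involving random points use almost all of those points. Consequently, if $\nu(A_{m-1})$ is large, almost all the extra points enter the span at the last step. In the plane, this means that two random points span a line much heavier than either of them. The Szemerédi–Trotter theorem shows that this is unlikely.

So $\nu(A_{m-1})$ is typically small. We do not need it to be zero: a broken-circuit count shows that $o(m)$ extra points have no asymptotic effect on the number of chambers.

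## 2. Preliminaries

Put $\gamma=d/n$. By enlarging $C$, **we may assume that $\gamma$ is smaller than a suitable absolute constant**. Since $d\ge2$, we have $n\ge2/\gamma$, so $n$ is large as well. We use both facts without further comment.

Fix a prime $q$ with $\gamma^{-2/5}\le q\le2\gamma^{-2/5}$, so that $q\le 2n^{2/5}$. Put
$$\eta=2/q,\qquad m'=M(n,d-1).$$
We have $\binom n{s-1}\le2\gamma\binom ns$ for $1\le s\le d$, and also $m\le m'(n+1)/d$ and $m\le(en/d)^d$. Hence
$$n^2/2\le m\le2^{n/100},\qquad m'\ge\gamma m/2,\qquad m'\ge16^{d-2}n,\qquad M(n,d-s)\le(2\gamma)^sm. \tag{1}$$
Termwise comparison gives, for $u\ge 1$,
$$M(u-1,t)\ge(1-t/u)\,M(u,t). \tag{2}$$

A subset of $\Omega$ is *independent* if its vectors $\phi(x)$ are linearly independent over $\mathbb R$. A *circuit* is a minimal dependent set. We write $\phi_{i,t}(x)$ for the vector of multilinear monomials of degree at most $t$ in the first $i$ coordinates of $x$.

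The next lemma is standard; for part (a), see Wei [16] and Keevash and Sudakov [11]. We include a proof valid over every field.

**Lemma 4.** Over any field, the following hold.

(a) If $u\ge0$ is an integer, $Z\subseteq\{0,1\}^i$ and $|Z|\ge2^u$, then $\phi_{i,t}(Z)$ has rank at least $M(u,t)$.

(b) A nontrivial linear relation among the vectors $\phi(x)$, $x\in\Omega$, has at least $2^{d+1}$ nonzero coefficients.

*Proof.* (a) Order the multilinear monomials by degree and then lexicographically. Let $\mathcal D$ be the family of sets $S$ whose monomial, as a function on $Z$, is not a combination of earlier monomials. Then $|\mathcal D|=|Z|$, and the rank in question is the number of members of $\mathcal D$ of size at most $t$. Multiplying a relation by a variable shows that $\mathcal D$ is closed under taking subsets.

Suppose the rank is less than $M(u,t)$. Then for some $s\le\min(t,u)$ there are fewer than $\binom us$ members of size $s$. So no member has size greater than $u$. By the Kruskal–Katona theorem, there are fewer than $\binom u{s'}$ members of size $s'$ whenever $s<s'\le u$. Thus $|\mathcal D|<M(u,t)+\sum_{s'>t}\binom u{s'}=2^u$, a contradiction.

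(b) Let $v\ne0$ be a function on $\Omega$ orthogonal to all polynomials of degree at most $d$. It is orthogonal to $1$, so its support has at least two points. This proves the case $d=0$. For $d\ge1$, choose a coordinate that is not constant on the support. The restrictions of $v$ to the two corresponding half-cubes, extended by zero, are nonzero and orthogonal to all polynomials of degree at most $d-1$. Apply induction. ∎

We also use Odlyzko's observation [13]. If vectors $w_a$ over a field have rank at least $r$, and the $\xi_a$ are independent uniform bits, then
$$\Pr\Bigl(\sum_a\xi_aw_a=0\Bigr)\le2^{-r}. \tag{3}$$
To see this, condition on the bits outside a maximal independent subfamily.

## 3. There are no short relations

Put $k=m+2$. Let $b_j$ be the probability that $x_1,\dots,x_j$ are distinct and satisfy a relation
$$\sum_{a=1}^jv_a\phi(x_a)=0\quad\text{over }\mathbb F_q,\qquad v_1,\dots,v_j\ne0. \tag{4}$$

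**Lemma 5.** For every $1\le j\le(1-\eta)k$, we have $\binom kjb_j\le2^{-6n/5}$.

*Proof.* All linear algebra in this proof is over $\mathbb F_q$. Write $x_{a,i}$ for the $i$th coordinate of $x_a$. By Lemma 4(b), $b_j=0$ for $j<8$.

**Case 1: $8\le j\le m'/2$.** Let $L$ be the largest integer with $L\le n/3$ and $j\le2^{-10\gamma L}m'$. Then $L\ge\lfloor1/(10\gamma)\rfloor$. By (2),
$$M(n-2L,d-1)\ge(1-3\gamma)^{2L}m'\ge2^{-10\gamma L}m'\ge j.$$

Put $w_a=\phi_{n-L,d-1}(x_a)$. By Lemma 4(a), each $w_a$ lies in the span of its predecessors with conditional probability at most $2^{-L}$. So $w_1,\dots,w_j$ have rank less than $j/2$ with probability at most $2^j2^{-Lj/2}$.

Condition on $w_1,\dots,w_j$, and suppose their rank is at least $j/2$. For a fixed $v$, relation (4) implies $\sum_ax_{a,i}v_aw_a=0$ for each of the last $L$ coordinates $i$. These $L$ events are independent, and by (3) each has probability at most $2^{-j/2}$. Summing over $v$ gives
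$$b_j\le2\bigl(q2^{-L/2}\bigr)^j.$$

If $L=\lfloor n/3\rfloor$, then (1) gives $kq2^{-L/2}\le2^{-0.155n}$. As $j\ge8$, we obtain $\binom kjb_j\le2\cdot2^{-1.24n}$, which suffices.

Otherwise $L+1\le n/3$ and $j>2^{-10\gamma(L+1)}m'$. By (1), this gives
$$j\ge2^{-4d}m'\ge n/256,\qquad k/j\le4\gamma^{-1}2^{10\gamma(L+1)}.$$
Since $L\ge\lfloor1/(10\gamma)\rfloor$,
$$\binom kjb_j\le2\Bigl(4eq\gamma^{-1}2^{10\gamma(L+1)-L/2}\Bigr)^j\le2\cdot2^{-Lj/4}\le2^{-2n}.$$

**Case 2: $j>m'/2$.** Here $j\ge n/2$ and $k/j\le8/\gamma$. Now put $L=\lceil10\log_2(1/\gamma)\rceil$. For $L\le i<n$, define
$$w_a^i=\phi_{i,d-1}(x_a),\qquad r_i=\min\{M(i-L,d-1),\lceil j/4\rceil\}.$$
Let $E_i$ be the event that every subfamily of at least $j/2$ of the vectors $w_1^i,\dots,w_j^i$ has rank at least $r_i$.

If $E_i$ fails, there are disjoint index sets $B,B'$, with $|B|<r_i$ and $|B'|\ge j/4$, such that the vectors indexed by $B'$ lie in the span of those indexed by $B$. Lemma 4(a) gives $\Pr(E_i^c)\le3^j2^{-Lj/4}$. Therefore
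$$\binom kj\sum_i\Pr(E_i^c)\le n\bigl(24e\gamma^{3/2}\bigr)^j\le2^{-2n}. \tag{5}$$

Fix $v$. Relation (4) implies each of the events
$$D_i:\quad\sum_ax_{a,i+1}v_aw_a^i=0\qquad(L\le i<n).$$
Suppose that, given the first $i$ coordinates of all the points, $D_i$ has probability at most $\beta^{r_i}$ whenever $E_i$ holds. Exposing the coordinates in order then gives
$$\Pr\Bigl(\bigcap_i(E_i\cap D_i)\Bigr)\le\beta^r,\qquad r=\sum_ir_i.$$
By (5), it suffices to find such a $\beta$, valid for all $v$, with
$$\binom kj(q-1)^j\beta^r\le2^{-2n}. \tag{6}$$

Classifying nonempty sets by their largest element gives
$$\sum_{i=L}^{n-1}M(i-L,d-1)=M(n-L,d)-1\ge(1-L\gamma)m-1. \tag{7}$$
The inequality holds because each variable occurs in at most $\gamma m$ of the $m$ monomials.

*Case 2a: $j\le\gamma^{1/10}m$.* By (3) we can take $\beta=1/2$. Since $j/4\ge m'/8$, we have $r_i\ge M(i-L,d-1)/8$. Hence $r\ge m/10$ by (7). Also
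$$\binom kjq^j\le\bigl(2eq\gamma^{-1/10}\bigr)^{\gamma^{1/10}m}\le2^{m/20}.$$
Since $m\ge n^2/2$, this proves (6).

*Case 2b: $j>\gamma^{1/10}m$.* Now $j/4\ge m'$, so $r_i=M(i-L,d-1)\le m'$ and $r$ equals the sum in (7). On $E_i$ we can greedily choose
$$R=\lfloor j/(2m')\rfloor\ge\gamma^{-9/10}/5$$
disjoint index sets $B_1,\dots,B_R$, each indexing $r_i$ independent vectors.

We use a Fourier argument in the style of Halász [8]. Let $t$ be a uniform vector in $\mathbb F_q^{M(i,d-1)}$. For each $s$, the values $v_a\langle t,w_a^i\rangle$, $a\in B_s$, are independent and uniform in $\mathbb F_q$. Fourier inversion and Hölder's inequality bound the conditional probability of $D_i$ by
$$\mathbb E_t\prod_{s=1}^R\prod_{a\in B_s}\Bigl|\cos\frac{\pi v_a\langle t,w_a^i\rangle}{q}\Bigr|\le\Bigl(\frac1q\sum_{u=0}^{q-1}\Bigl|\cos\frac{\pi u}q\Bigr|^R\Bigr)^{r_i}.$$
Each term with $u\neq0$ is at most $e^{-R/q^2}\le\exp(-\gamma^{-1/10}/20)\le\gamma/q$. So we can take $\beta=(1+\gamma)/q$.

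Since $k-j\ge2k/q$, Chernoff's inequality gives
$$\binom kj(q-1)^j=q^k\Pr\bigl(\operatorname{Bin}(k,1/q)=k-j\bigr)\le q^ke^{-k/(3q)}.$$
By (7), the left side of (6) is at most
$$q^3\exp\Bigl(m\Bigl(\gamma+L\gamma\ln q-\frac1{3q}\Bigr)\Bigr)\le q^3e^{-m/(4q)}\le2^{-2n}.$$
The last step uses $m\ge n^2/2$ and $q\le2n^{2/5}$. ∎

Let $G$ be the event that $x_1,\dots,x_{m+1}$ are distinct and that, **for every** $y\in\Omega$, each circuit in $A_{m+1}\cup\{y\}$ has more than $(1-\eta)(m+2)$ elements.

**Corollary 6.** $\Pr(G^c)\le2^{-n/10}$.

*Proof.* Integer vectors that are dependent over $\mathbb R$ are dependent over $\mathbb F_q$. So a circuit contains a nonempty set of distinct points satisfying a relation of the form (4). If some $y$ violates the condition, then $x_{m+2}$ equals such a $y$ with conditional probability at least $1/N$. By Lemma 5 and (1),
$$\Pr(G^c)\le\frac{m^2}N+N\sum_{j\le(1-\eta)k}\binom kjb_j\le\frac{m^2}N+k2^{-n/5}\le2^{-n/10}.\qquad∎$$

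## 4. Invertibility

**Lemma 7.** The probability that $7N/8\le|\operatorname{cl}(A_m)|$ and $\phi(A_m)$ does not span $\mathbb R^m$ is at most $ne^{-n/16}$.

*Proof.* On this event, take a primitive integer vector orthogonal to $\phi(A_m)$ and reduce it modulo $2$. This gives a nonzero multilinear polynomial over $\mathbb F_2$, of degree at most $d$, that vanishes on $A_m$. Its *weight*, the fraction of $\Omega$ on which it is nonzero, is at most $1/8$.

We count polynomials of small weight by the derivative method of Kaufman, Lovett and Porat [10], in the recursive form of [1]. Let $W_\ell$ be the number of polynomials of degree at most $d$ and weight at most $2^{-\ell}$. A nonzero one has weight at least $2^{-d}$, so $W_{d+1}=1$.

Let $3\le\ell\le d$, and let $f$ be counted by $W_\ell$. For independent uniform $h_1,\dots,h_{\ell-2}\in\mathbb F_2^n$, the derivative
$$x\longmapsto\sum_{I\subseteq[\ell-2]}f\Bigl(x+\sum_{i\in I}h_i\Bigr)$$
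has degree at most $d-\ell+2$. At each fixed $x$, it differs from $f(x)$ with probability at most $2^{\ell-2}2^{-\ell}=1/4$.

By Hoeffding's inequality, the majority of $10\ell$ independent such derivatives, with ties resolved as $0$, differs from $f(x)$ with probability at most $e^{-10\ell/8}\le2^{-\ell-2}$. So $f$ is within relative distance $2^{-\ell-2}$ of the majority of some $10\ell$ polynomials of degree at most $d-\ell+2$.

Two polynomials with the same approximant differ by a polynomial of weight at most $2^{-\ell-1}$. Hence $W_\ell\le2^{10\ell M(n,d-\ell+2)}W_{\ell+1}$, and (1) gives
$$\ln W_\ell\le m\sum_{i\ge\ell}10i(2\gamma)^{i-2}\le2^{-\ell-2}m.$$
A polynomial of weight greater than $2^{-\ell-1}$ vanishes on $A_m$ with probability at most $\exp(-2^{-\ell-1}m)$. The required probability is therefore at most
$$\sum_{\ell=3}^d\exp(-2^{-\ell-2}m)\le ne^{-n/16},$$
since $2^{-d}m\ge n/4$ by (1). ∎

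**Proof of Theorem 2(a).** Let $p_0$ be the probability that $\phi(x_1),\dots,\phi(x_m)$ do not form a basis.

On $G$, the set $A_{m+1}$ is dependent, so it contains a circuit with at least $(1-\eta)(m+1)$ elements. Each element of this circuit lies in the closure of the others. By symmetry,
$$\Pr\bigl(x_{m+1}\notin\operatorname{cl}(A_m)\bigr)\le\eta+\Pr(G^c).$$
By Lemma 7, the left side is at least $(p_0-ne^{-n/16})/8$. Since $\eta\ge n^{-2/5}$, Corollary 6 gives
$$p_0\le9\eta. \tag{8}$$
This proves (a). ∎

## 5. A weighted incidence bound

The Szemerédi–Trotter theorem [15] says that $a$ points and $b$ lines in the real plane have at most $C((ab)^{2/3}+a+b)$ incidences. It also holds in the real projective plane, since a projective map moves any finite configuration into an affine chart.

We need a weighted consequence whose constant does not depend on the range of the weights.

**Lemma 8.** Let $w$ be a finitely supported nonnegative measure of total mass at most $1$ on the real projective plane, and let $\varepsilon,\delta>0$. Call an ordered pair of distinct points $P,P'$ *exceptional* if the line $\ell$ through them satisfies
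$$w(P),\,w(P')\le\varepsilon\,w(\ell)\qquad\text{and}\qquad w(\ell)\le\delta.$$
Then
$$\sum_{(P,P')\text{ exceptional}}w(P)w(P')\le C(\sqrt\varepsilon+\delta).$$

*Proof.* Put $\kappa=\sqrt\varepsilon$. The sum is at most $1$, so we may assume that $\kappa$ is smaller than a suitable absolute constant.

Consider only the finitely many lines $\ell$ that contain at least two points of the support and have $w(\ell)\le\delta$. Call $P\in\ell$ *light on $\ell$* if $w(P)\le\varepsilon w(\ell)$. Let $u(\ell)$ be the total mass of the points that are light on $\ell$. It suffices to bound $\sum_\ell u(\ell)^2$.

If $u(\ell)\le\kappa w(\ell)$, then
$$u(\ell)^2\le2\kappa\,u(\ell)\bigl(w(\ell)-u(\ell)\bigr).$$
Two distinct points lie on only one line, so $\sum_\ell u(\ell)(w(\ell)-u(\ell))\le1$. These lines contribute at most $2\kappa$.

On each remaining line, every light point has mass at most $\kappa u(\ell)$. Let $\lambda$ and $t$ range over the integer powers of $2$. Let $\Lambda_\lambda$ be the number of remaining lines with $\lambda/2<u(\ell)\le\lambda$. This is zero unless $\lambda<2\delta$. Put
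$$\mu_t=t\,\bigl|\{P:t\le w(P)<2t\}\bigr|,\qquad S_\lambda=\sum_{t\le\kappa\lambda}t^{1/3}\mu_t^{2/3}.$$
Then $\sum_t\mu_t\le1$.

Apply Szemerédi–Trotter to these $\Lambda_\lambda$ lines and each class of points:
$$\frac{\lambda\Lambda_\lambda}2\le C\sum_{t\le\kappa\lambda}t\Bigl(\Bigl(\frac{\mu_t\Lambda_\lambda}t\Bigr)^{2/3}+\frac{\mu_t}t+\Lambda_\lambda\Bigr)\le C\bigl(S_\lambda\Lambda_\lambda^{2/3}+1+2\kappa\lambda\Lambda_\lambda\bigr).$$
As $\kappa$ is small, the last term can be absorbed into the left side. It follows that
$$\lambda^2\Lambda_\lambda\le C\bigl(S_\lambda^3/\lambda+\lambda\bigr). \tag{9}$$

By Hölder's inequality,
$$\frac{S_\lambda^3}{\lambda}\le\frac1\lambda\Bigl(\sum_{t\le\kappa\lambda}t^{1/3}\Bigr)^2\sum_{t\le\kappa\lambda}t^{1/3}\mu_t^2\le C\kappa^{2/3}\sum_{t\le\kappa\lambda}(t/\lambda)^{1/3}\mu_t^2.$$
For each $t$ we have $\sum_{\lambda\ge t/\kappa}(t/\lambda)^{1/3}\le C\kappa^{1/3}$. Hence $\sum_\lambda S_\lambda^3/\lambda\le C\kappa$. Summing (9) over $\lambda<2\delta$ completes the proof. ∎

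## 6. A random hyperplane contains few extra points

Call a set $A\subseteq\Omega$ of size $m-1$ *robust* if it is independent and, for each $y\in\operatorname{cl}(A)\setminus A$, the expansion of $\phi(y)$ in terms of $\phi(A)$ has at least $(1-\eta)m$ nonzero coefficients.

The support of this expansion, together with $y$, is a circuit. Also $(1-\eta)(m+2)\ge(1-\eta)m+1$. So Corollary 6 and (8) give
$$\Pr(A_{m-1}\text{ is robust})\ge1-10\eta. \tag{10}$$

Let $A$ be robust and $a\in A$. Then $\nu(A\setminus\{a\})$ counts the points $y\in\operatorname{cl}(A)\setminus A$ whose expansion has coefficient zero at $a$. Each expansion has at most $\eta(m-1)$ zero coefficients, so
$$\frac1{m-1}\sum_{a\in A}\nu(A\setminus\{a\})\le\eta\,\nu(A). \tag{11}$$

**Proof of Theorem 2(b).** Write
$$A=A_{m-1},\quad B=A_{m-3},\quad a=x_{m-2},\quad b=x_{m-1},\quad \nu=\nu(A),\quad \delta=\sqrt\eta.$$
We have $\mathbb E|\operatorname{cl}(A)|/N=\Pr(x_m\in\operatorname{cl}(A))\le p_0$. Markov's inequality and (8) give
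$$\Pr(\nu>\delta N)\le9\sqrt\eta. \tag{12}$$

Let $F$ be the event that $A$ is robust and $K\le\nu\le\delta N$. Let $F'$ be the event that $F$ holds and
$$\nu(A\setminus\{a\})\le4\eta\nu,\qquad\nu(A\setminus\{b\})\le4\eta\nu.$$
The event $F$ depends only on the set $A$. Given such a set, each of $a$ and $b$ is uniform in it. By (11) and Markov's inequality, each of the two displayed conditions fails with conditional probability at most $1/4$. Thus $\Pr(F)\le2\Pr(F')$.

To bound $\Pr(F')$, condition instead on $x_1,\dots,x_{m-3}$. We may assume their vectors are linearly independent, since otherwise $F'$ fails. The quotient $\mathbb R^m/\operatorname{span}\phi(B)$ has dimension $3$. Each $y\in\Omega\setminus\operatorname{cl}(B)$ therefore determines a point $P_y$ of a real projective plane. Define
$$w(P)=\frac{|\{y\in\Omega\setminus\operatorname{cl}(B):P_y=P\}|}N.$$
This measure depends only on $B$. The conditional probability that $(P_a,P_b)=(P,P')$ is $w(P)w(P')$.

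On $F'$, the points $P_a$ and $P_b$ are defined and distinct. We have
$$Nw(P_a)=|\operatorname{cl}(B\cup\{a\})\setminus\operatorname{cl}(B)|\le1+\nu(A\setminus\{b\})\le(1/K+4\eta)\nu,$$
and the same bound holds for $Nw(P_b)$. The line $\ell$ through $P_a$ and $P_b$ satisfies $Nw(\ell)=|\operatorname{cl}(A)\setminus\operatorname{cl}(B)|$. Since $\operatorname{cl}(B)\subseteq\operatorname{cl}(A\setminus\{a\})$,
$$\nu/2\le\nu-\nu(A\setminus\{a\})\le Nw(\ell)\le\nu+2\le3\delta N.$$

So $(P_a,P_b)$ is exceptional in the sense of Lemma 8, with parameters $2/K+8\eta$ and $3\delta$. That lemma gives
$$\Pr(F')\le C\bigl(K^{-1/2}+\sqrt\eta\bigr).$$
Together with (10), (12) and $\eta\le2\gamma^{2/5}$, this proves (b). ∎

**Proof of Theorem 2(c).** Condition on $A_{m-1}$ being a given robust set with $\nu(A_{m-1})<K$. By (11), the conditional probability that $\nu(A_{m-2})\ge1$ is at most $\eta K$. Hence
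$$\Pr(\nu(A_{m-2})\ge1)\le10\eta+C\bigl(K^{-1/2}+\gamma^{1/5}\bigr)+\eta K.$$
Take $K=\eta^{-2/3}$. ∎

## 7. Counting chambers and facets

Consider a list of $J$ nonzero vectors spanning $\mathbb R^s$, with parallel vectors allowed. Given a linear order on the list, a *broken circuit* is a circuit with its first element removed. By the theorems of Whitney and Zaslavsky (see [18]), the number of chambers of the arrangement of orthogonal hyperplanes equals the number of subsets of the list that contain no broken circuit.

If $A$ is independent and $y\notin A$ lies in its span, write $\Gamma(y,A)$ for the unique circuit in $A\cup\{y\}$.

**Lemma 9.** Let $\mathcal F$ be a family of independent $(s-1)$-subsets of the list. Suppose that each $A\in\mathcal F$ spans at most $K$ further elements $y$ of the list, and that $|\Gamma(y,A)|\ge h$ for each of them. Then the arrangement has at least
$$2|\mathcal F|\Bigl(1-\frac sJ-\frac Kh\Bigr)$$
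chambers.

*Proof.* Order the list uniformly at random, and let $z$ be its first element. An independent set $A$ contains a broken circuit only if some $y\notin A$ in its span is the first element of $\Gamma(y,A)$. For $A\in\mathcal F$, this has probability at most $K/h$. Also $\Pr(z\in A)\le s/J$.

If neither event occurs, then neither $A$ nor $A\cup\{z\}$ contains a broken circuit, because no broken circuit contains $z$. All the sets obtained in this way are distinct. Take expectations. ∎

**Proof of Theorem 1.** Let $\mathcal F$ be the family of robust sets $A$ with $\nu(A)<q$. By (10) and Theorem 2(b) with $K=q$,
$$1-C\gamma^{1/5}\le\Pr(A_{m-1}\in\mathcal F)=\frac{|\mathcal F|\,(m-1)!}{N^{m-1}}\le\frac{|\mathcal F|}{\binom N{m-1}}.$$
Pascal's identity and (1) give
$$Q(n,d)=2\left[\binom N{m-1}+\binom N{m-3}+\cdots\right]\le2(1+\gamma)\binom N{m-1}.$$
Consequently
$$2|\mathcal F|\ge(1-C\gamma^{1/5})\,Q(n,d). \tag{13}$$

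Apply Lemma 9 to the vectors $\phi(x)$, $x\in\Omega$, with $K=q$ and $h=m/2$. By (1) and $\gamma\ge2/n$, we have $m/N+2q/m\le\gamma$. So $T(n,d)\ge2(1-\gamma)|\mathcal F|$, and (13) proves the lower bound.

Finally, if $d=o(n)$, then $m^2=o(N)$, and so $Q(n,d)\sim2N^{m-1}/(m-1)!$. ∎

**Proof of Theorem 3.** The upper bound is [3, Proposition 4.19]. For the lower bound we count chambers of restrictions, as Xie [17] did for $d=1$.

By [3, Propositions 4.1 and 4.3], the specification number of a function is the number of facets of its chamber. The incidence identity [3, Lemma 5.1] then gives
$$T(n,d)\,\bar\sigma_{n,d}=2\sum_{x\in\Omega}r_x,$$
where $r_x$ is the number of chambers of the restriction of $\mathcal A$ to $H_x$.

This restriction is the arrangement defined by the $N-1$ nonzero images of the vectors $\phi(y)$, $y\ne x$, in $\mathbb R^m/\mathbb R\phi(x)$. Suppose $x\in A\in\mathcal F$. In the quotient, $A\setminus\{x\}$ is independent and spans fewer than $q$ further elements. The corresponding circuits are the sets $\Gamma(y,A)\setminus\{x\}$, each of size at least $m/2$. Lemma 9 gives
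$$r_x\ge2(1-\gamma)\,|\{A\in\mathcal F:x\in A\}|.$$
Summing over $x$, we obtain $T(n,d)\,\bar\sigma_{n,d}\ge4(1-\gamma)(m-1)|\mathcal F|$. The result follows from (13) and $T(n,d)\le Q(n,d)$. ∎
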